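\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem*{definition-no}{Definition}
\numberwithin{equation}{section}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Conjugacy of automorphisms of non-type I C*-algebras]{Conjugacy of automorphisms of any non-type I C*-algebra is a complete orbit equivalence relation}
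\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gardella and Lupini proved that conjugacy and cocycle conjugacy of automorphisms of $\mathcal{O}_2$ are not Borel. We show that for every separable C*-algebra which is not of type I, conjugacy of automorphisms is a complete orbit equivalence relation. This is the largest complexity it can have, and it is already attained on the inner automorphisms. No nuclearity or tensorial absorption is assumed. In particular, conjugacy of automorphisms of a simple separable unital C*-algebra is Borel only for matrix algebras. We also show that for every nonzero separable $\mathcal{Z}$-stable C*-algebra and every $d\geq 2$, isomorphism of countable graphs is Borel reducible to both conjugacy and cocycle conjugacy of automorphisms of order $d$. All of these relations are therefore complete analytic sets.
\end{abstract}

\maketitle
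\tableofcontents

\section{Introduction}

A separable C*-algebra is of \emph{type I} if the range of each of its irreducible representations contains a nonzero compact operator. Glimm \cite{Gli} showed that this condition marks the line between the algebras whose irreducible representations can be concretely classified and those for which this is impossible. Every simple unital infinite dimensional C*-algebra lies on the second side of the line. This paper concerns the classification of the automorphisms of such algebras.

For a separable C*-algebra $A$, pointwise norm convergence makes $\Aut(A)$ a Polish group. Automorphisms $\alpha$ and $\beta$ are \emph{conjugate} if $\gamma\alpha\gamma^{-1}=\beta$ for some $\gamma\in\Aut(A)$. They are \emph{cocycle conjugate} if $\gamma\alpha\gamma^{-1}=\Ad(u)\beta$ for some $\gamma\in\Aut(A)$ and some unitary multiplier $u$ of $A$.

\begin{definition-no}
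An equivalence relation $E$ on a standard Borel space is \emph{Borel reducible} to another one, $F$, if there is a Borel map $f$ with $xEy\Leftrightarrow f(x)Ff(y)$. The orbit equivalence relation of a Borel action of a Polish group is \emph{complete} if every relation of this kind is Borel reducible to it.
\end{definition-no}

Isomorphism of separable C*-algebras \cite{Sab} and homeomorphism of compact metrizable spaces \cite{Zie} are Borel bireducible with a complete orbit equivalence relation. Isomorphism of countable graphs lies strictly lower. Still, isomorphism in any class of countable structures reduces to it, and it is a complete analytic set of pairs. In particular it is not Borel.

Gardella and Lupini \cite{GL} proved that conjugacy and cocycle conjugacy of automorphisms of the Cuntz algebra $\mathcal{O}_2$ are complete analytic sets, and that every Borel isomorphism relation of countable structures reduces to them. They did so by coding abelian groups in automorphisms of prime order. For $\mathcal{O}_2$, later work on abelian groups and modules by Paolini and Shelah \cite{PS} and by Laskowski and Ulrich \cite{LU} raises the resulting lower bound to graph isomorphism. Kerr, Lupini and Phillips \cite{KLP} showed that automorphisms of algebras absorbing the Jiang--Su algebra $\cZ$ cannot be classified up to conjugacy by countable structures. Both of these results on automorphisms use tensorial absorption. For unitary equivalence of automorphisms, which is always Borel, nonclassification is known without such a hypothesis \cite{Lup}.

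Our main result (Theorem \ref{thm:A}) determines the complexity of conjugacy exactly: \emph{if $A$ is any separable C*-algebra which is not of type I, then conjugacy of automorphisms of $A$ is a complete orbit equivalence relation, and so is its restriction to inner automorphisms.} Besides $\mathcal{O}_2$, this covers the reduced C*-algebras of nonabelian free groups and the nonclassifiable simple nuclear algebras. For simple unital algebras it yields a dichotomy (Corollary \ref{cor:dich}), which answers the part of \cite[Question 6.4]{GL} concerning conjugacy.

Our second result (Theorem \ref{thm:B}) concerns cocycle conjugacy: \emph{if $A$ is any nonzero separable $\cZ$-stable C*-algebra and $d\geq2$, then graph isomorphism is Borel reducible to conjugacy and to cocycle conjugacy of automorphisms of $A$ of order $d$.} Here $A$ need not be simple, unital or nuclear, and its $K$-theory is arbitrary. We have not been able to replace $\cZ$-stability by the failure of type I in this statement.

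To prove the main result we attach to a compact set $K$ a positive element $h_K$, lying in a fixed Glimm-type subalgebra, such that the states vanishing on $h_K$ determine $K$. A homeomorphism $K\to K'$ produces unitaries which approximately conjugate $h_K$ to $h_{K'}$. For this we use the Oxtoby--Prasad theorem together with Hall's marriage theorem, an idea taken from the work of Dai, Deng, Shi, Wu and Yang \cite{Dai} on minimal homeomorphisms. The unitaries so obtained need not converge to an automorphism of $A$. We correct them by a variant of the method of Kishimoto, Ozawa and Sakai \cite{KOS}. The new point is that the corrections can be made to commute \emph{exactly} with $h_K$. This is possible because $h_K$ is built from Cantor functions, which forces it to be diagonalizable on the relevant Hilbert module. For another use of Glimm's construction in the study of automorphisms, see \cite{Nog}.

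For the second result we follow \cite{GL} in tensoring one special action with a family of algebras. On $\mathcal{O}_2$ the special action is due to Izumi \cite{Izu04}. Most of our work goes into constructing a substitute for it on an arbitrary $\cZ$-stable algebra.

The paper is organized as follows. Section \ref{sec:glimm} contains the version of Glimm's theorem that we need. In Section \ref{sec:code} we define the elements $h_K$, and in Section \ref{sec:conj} we prove the main result. Section \ref{sec:cocycle} treats cocycle conjugacy, and Section \ref{sec:final} lists some questions.

Throughout, $\wt A$ is $A$ with a new unit adjoined, tensor products are minimal, and ideals are closed and two-sided. Homomorphisms between C*-algebras preserve adjoints, and ``ucp'' means unital and completely positive. We write $\M_k$ for the $k\times k$ matrices, with matrix units $e_{ij}$, and $\theta_{\xi,\eta}$ for the operator $\xi\langle\eta,\cdot\rangle$ on a Hilbert space or module. We regard $A$ as the subalgebra of constant sequences in $A_\infty=\ell^\infty(A)/c_0(A)$.

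\section{A version of Glimm's theorem}\label{sec:glimm}

In Sections \ref{sec:glimm}--\ref{sec:conj}, $A$ is a separable C*-algebra which is not of type I. Fix an irreducible representation $\pi$ of $A$ on $H$ with $\pi(A)\cap\cK(H)=0$.

\subsection{Background on excision}

If $R\subseteq A$ is a hereditary subalgebra with $\pi(R)\neq0$, then $R$ acts irreducibly on the infinite dimensional space $\overline{\pi(R)H}$. We will use two standard facts.

\begin{lemma}\label{lem:tools}
Let $R$ be as above, and let $\omega$ be the state given by a unit vector in $\overline{\pi(R)H}$.
\begin{enumerate}
\item For every finite $F\subseteq R$ and $\varepsilon>0$, there is a hereditary subalgebra $R'\subseteq R$ with $\pi(R')\neq0$ such that $\|xay-\omega(a)xy\|\leq\varepsilon$ for all $a\in F$ and all contractions $x,y\in R'$.
\item For every $k$, there is a homomorphism $\sigma\colon C_0((0,1],\M_k)\to R$ such that $\pi\sigma$ contains evaluation at $1$ as a subrepresentation.
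\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Proposition 2.2]{AAP} there is a positive contraction $e\in R$ with $\omega(e)=1$ and $\|eae-\omega(a)e^2\|\leq\varepsilon/4$ for $a\in F$. Take $R'$ to be the hereditary subalgebra generated by $(e-1/2)_+$. Part (2) is Glimm's lemma. It follows from Kadison's transitivity theorem and projectivity of the cone over $\M_k$; see \cite{Lor}.
\end{proof}

\subsection{Telescopes}

Fix integers $k_1,k_2,\ldots\geq2$, to be specified in Section \ref{sec:code}. Set $\sF_0=\C$ and $\sF_n=\M_{k_1}\otimes\cdots\otimes\M_{k_n}$, and let $\sF=\overline{\bigcup_n\sF_n}$ be the associated UHF-algebra. Its \emph{telescope} is
\[
T=\{x\in C([0,\infty],\sF)\colon x(t)\in\sF_n\text{ whenever }t\leq n\}.
\]
Let $T_n$ consist of the elements of $T$ which are constant on $[n,\infty]$. The union of the $T_n$ is dense in $T$. Moreover, $T_{n+1}$ is the vector space direct sum of $T_n$ and the ideal $I_n\cong C_0((0,1],\sF_{n+1})$ of elements of $T_{n+1}$ vanishing on $[0,n]$. For $x\in T_n$ and $y\in I_n$ we have $xy=x(\infty)y$.

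The first two parts of the next proposition are essentially Glimm's construction. The third will provide the eigenvectors used in Lemma \ref{lem:diag}.

\begin{proposition}\label{prop:glimm}
There are a unital homomorphism $\varphi\colon T\to\wt A$, a ucp map $\Gamma\colon\wt A\to\sF$, and Cantor sets $P_n\subseteq(n,n+1)$ for $n\geq0$, with the following properties.
\begin{enumerate}
\item $\Gamma(\varphi(x))=x(\infty)$ for all $x\in T$.
\item For $a\in\wt A$ and $\varepsilon>0$, there are $n$ and $z\in\sF_n$ such that $\|z-\Gamma(a)\|\leq\varepsilon$ and $\|\varphi(x)a\varphi(y)-\varphi(xzy)\|\leq\varepsilon$ for all contractions $x,y\in T$ vanishing on $[0,n+1]$.
\item There are continuous functions $\chi_n\colon[0,\infty]\to[0,1]$, equal to $1$ near $P_0\cup\cdots\cup P_{n-1}$, such that $\Gamma(a^*\varphi(\chi_n)^2a)\to0$ for all $a\in\wt A$.
\end{enumerate}
\end{proposition}

\begin{proof}
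Let $(a_i)$ be dense in $\wt A$. We define $\varphi$ on $T_n$ by recursion, together with a hereditary subalgebra $R_n\subseteq A$ with $\pi(R_n)\neq0$, and a homomorphism $\Lambda_n\colon\sF_n\otimes R_n\to A$, such that
\[
\Lambda_n(e_{11}\otimes c)=c,\qquad \varphi(x)\Lambda_n(z\otimes c)=\Lambda_n(x(\infty)z\otimes c)
\]
for $c\in R_n$, $z\in\sF_n$ and $x\in T_n$. Start with $R_0=A$, and suppose that stage $n$ has been reached.

By Kadison's transitivity theorem, there are a unit vector $\xi$ and a positive contraction $c\in R_n$ with $\pi(c)\xi=\xi$. The vectors $\pi\Lambda_n(e_{i1}\otimes c)\xi$ are orthonormal. Compression to their span is a ucp map $\Gamma_n\colon\wt A\to\sF_n$, and $\Gamma_n(\varphi(x))=x(\infty)$ for $x\in T_n$.

The sets $P_l$ are built by Cantor schemes, starting from one closed interval in each $(l,l+1)$. The formula $g\mapsto\sum_{i\leq n}\operatorname{Tr}\Gamma_n(a_i^*\varphi(g)a_i)$ defines a finite measure $\mu$ on $[0,n]$. For every $l<n$, replace each current interval in $(l,l+1)$ by two disjoint nondegenerate closed subintervals of at most half its length. Since $\mu$ has only countably many atoms, we can arrange that the union of the new intervals has measure less than $2^{-n}$. Choose $\chi_n$ supported in $(0,n)$, equal to $1$ near this union, and with $\int\chi_n^2\,d\mu<2^{-n}$. Put
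\[
F_n=\{a_i,\ a_i^*\varphi(\chi_n)^2a_i\colon i\leq n\}.
\]

Apply Lemma \ref{lem:tools}(1) to $\xi$ and the finite subset of $R_n$ consisting of $c$ and the elements $\Lambda_n(e_{1i}\otimes c)a\Lambda_n(e_{j1}\otimes c)$ for $a\in F_n$. Including $c$ ensures that it acts almost as a unit on $R'$. If the tolerance is small enough, then
\begin{equation}\label{eq:stage}
\|\Lambda_n(x)a\Lambda_n(y)-\Lambda_n(x(\Gamma_n(a)\otimes1)y)\|\leq2^{-n}
\end{equation}
for all $a\in F_n$ and all contractions $x,y\in\sF_n\otimes R'$.

Lemma \ref{lem:tools}(2), after rescaling, gives $\sigma\colon C_0((0,2],\M_{k_{n+1}})\to R'$ such that $\pi\sigma$ contains evaluation at $2$. Extend each $y\in I_n=C_0((0,1],\sF_{n+1})$ to be constant on $[1,2]$, and set $\varphi(y)=\Lambda_n((\id\otimes\sigma)(y))$. This extends $\varphi$ to a homomorphism on $T_{n+1}$. Let $R_{n+1}$ be the hereditary subalgebra generated by $\sigma(C_0(1,2]\otimes e_{11})$. With $v_i=\sigma(\min(t,1)e_{i1})$, define
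\[
\Lambda_{n+1}(z\otimes e_{ij}\otimes b)=\Lambda_n(z\otimes v_ibv_j^*)\qquad(z\in\sF_n,\ b\in R_{n+1}).
\]
This completes the recursion.

Let $g\in I_n$ be a scalar function with $0\leq g\leq1$ and $g(\infty)=1$. By \eqref{eq:stage},
\[
\|\varphi(g)a\varphi(g)-\varphi(g^2\Gamma_n(a))\|\leq2^{-n}\qquad(a\in F_n).
\]
For $m>n$, the element $\varphi(g)$ is in the multiplicative domain of $\Gamma_m$ and is mapped to $1$. Hence $\|\Gamma_m(a)-\Gamma_n(a)\|\leq2^{-n}$ for $a\in F_n$. So the maps $\Gamma_n$ converge pointwise to a ucp map $\Gamma$, which satisfies (1). Part (2) follows with $z=\Gamma_n(a)$, because $gx=x$ whenever $x$ vanishes on $[0,n+1]$. Finally, $\|\Gamma(a_i^*\varphi(\chi_n)^2a_i)\|\leq2^{1-n}$ for $i\leq n$, which gives (3).
\end{proof}

For each $n$, fix a \emph{Cantor function} $f_n\colon[0,\infty]\to[0,1]$. This is a continuous function which is $0$ on $[0,n]$, is $1$ on $[n+1,\infty]$, and is locally constant outside $P_n$.

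\section{Coding compact spaces by positive elements}\label{sec:code}

\subsection{Matrix models}

Let $Q=[0,1]^{\{1,2,\ldots\}}$ be the Hilbert cube, with the metric $\sup_i2^{-i}|x_i-y_i|$. Denote by $\mathcal{X}$ the Polish space of nonempty compact subsets of the face $\{x\in Q\colon x_1=0\}$. For $K\in\mathcal{X}$, set
\[
B_K=\{b\in C(Q,\M_2)\colon b(x)\in\C1\text{ for all }x\in K\}.
\]
The space of characters of $B_K$ is homeomorphic to $K$.

For $n\geq1$, let $Q_n$ be the finite set of $x\in Q$ with $2^nx_i\in\Z$ for $i\leq n$ and $x_i=0$ for $i>n$. Put $H_n=\ell^2(Q_n)\otimes\C^2$, and let $\rho_n\colon B_K\to B(H_n)$ be the direct sum of the evaluations at the points of $Q_n$. The functions
\[
\ell_{n,x}(z)=\prod_{i\leq n}\max\{0,1-2^n|z_i-x_i|\}\qquad(x\in Q_n)
\]
form a partition of unity on $Q$, and
\begin{equation}\label{eq:hat}
\ell_{n,x}=\sum_{x'\in Q_{n+1}}\ell_{n,x}(x')\,\ell_{n+1,x'}.
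\end{equation}
Call $x\in Q_n$ \emph{active} at level $n$ if $\ell_{n,x}$ does not vanish identically on $K$. Let $E_{n,x}\colon\M_2\to\M_2$ be the tracial expectation onto the scalars if $x$ is active, and the identity otherwise. Define a ucp map $\psi_n\colon B(H_n)\to B_K$ by
\[
\psi_n(y)=\sum_{x\in Q_n}\ell_{n,x}E_{n,x}(y_{xx}).
\]
Also let $H_0=\C$, and let $\psi_0$ be the unital map.

If $x'$ is active at level $n+1$ and $\ell_{n,x}(x')>0$, then $x$ is active at level $n$ by \eqref{eq:hat}. Thus $\psi_n(y)(x')$ is a scalar for active $x'$, and a second use of \eqref{eq:hat} gives
\begin{equation}\label{eq:cons}
\psi_{n+1}\rho_{n+1}\psi_n=\psi_n.
\end{equation}
Moreover, $\|\psi_n\rho_n(b)-b\|$ is at most three times the modulus of continuity of $b$ at $2^{-n}$. So $\psi_n\rho_n(b)\to b$ for all $b\in B_K$. In particular the Lipschitz elements are dense in $B_K$, and for them the error is $O(2^{-n})$.

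We now specify $k_{n+1}=2\dim H_n\dim H_{n+1}$, which does not depend on $K$. Write $\C^{k_n}=\C^{k_n/2}\otimes\C^2$, and let $s_n=1\otimes e_{21}\in\M_{k_n}$. By Stinespring's theorem there is an isometry $V_n\colon H_{n+1}\to H_n\otimes\C^{k_{n+1}}$ such that
\[
V_n^*(y\otimes1)V_n=\rho_{n+1}\psi_n(y),\qquad V_nV_n^*\leq1\otimes s_{n+1}^*s_{n+1}.
\]
We choose $V_n$ to depend only on the set of active points at level $n$. Define isometries $\iota_n\colon H_n\to\C^{k_1}\otimes\cdots\otimes\C^{k_n}$ by $\iota_0=1$ and $\iota_{n+1}=(\iota_n\otimes1)V_n$, and put
\[
r_n=\iota_n\iota_n^*\in\sF_n,\qquad b^{(n)}=\iota_n\rho_n(b)\iota_n^*\in\sF_n\quad(b\in B_K).
\]
The projections $r_n$ decrease in $\sF$. Regarding $s_n$ as an element of the $n$-th tensor factor, we have $r_n\leq s_n^*s_n$ and $s_nr_ns_n^*\leq r_{n-1}-r_n$.

Let $y=(\rho_n(b)\otimes1)V_n-V_n\rho_{n+1}(b)$. Then $y^*y$ is the image under $\rho_{n+1}$ of
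\begin{equation}\label{eq:defect}
\psi_n\rho_n(b^*b)-\psi_n\rho_n(b)^*b-b^*\psi_n\rho_n(b)+b^*b,
\end{equation}
which tends to $0$, at the rate $O(2^{-n})$ if $b$ is Lipschitz. Therefore
\begin{equation}\label{eq:comm}
\|b^{(n)}r_{n+1}-b^{(n+1)}\|\to0,\text{ summably if $b$ is Lipschitz.}
\end{equation}

By \eqref{eq:cons} there is a ucp map $\Psi\colon\sF\to B_K$ with $\Psi(z)=\psi_n(\iota_n^*z\iota_n)$ for $z\in\sF_n$. If $z\in\sF_l$ and $n>l$, then $r_nzr_n=\Psi(z)^{(n)}$. Also $\Psi(r_n)=1$ and $\Psi(b^{(n)})=\psi_n\rho_n(b)$.

\subsection{The elements \texorpdfstring{$h_K$}{hK}}

For $n\geq1$ put $e_n=f_nr_n\in T$, so that $e_ne_{n+1}=e_{n+1}$. Define
\[
h=1-\sum_{n\geq1}2^{-n}e_n\in T,\qquad h_K=\varphi(h)\in\wt A.
\]
Being active is an open condition on $K$, and $e_n$ depends on finitely many such conditions. Hence $K\mapsto h_K$ is Borel.

Set $\Theta=\Psi\Gamma\colon\wt A\to B_K$. This ucp map has dense range, because $\Theta(\varphi(f_nb^{(n)}))=\psi_n\rho_n(b)$. Consider the hereditary subalgebras
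\[
D_n=\{x\in T\colon x=r_nxr_n\text{ and }x\text{ vanishes on }[0,n+1]\}.
\]
Note that $e_{n+1}\in D_n$ and that $e_n$ acts as a unit on $D_n$. By Proposition \ref{prop:glimm}(2), for every $a\in\wt A$ we have
\begin{equation}\label{eq:exc}
\sup\big\{\|\varphi(x)a\varphi(y)-\varphi(x\,\Theta(a)^{(n)}y)\|\colon x,y\in D_n\text{ contractions}\big\}\to0.
\end{equation}

\begin{proposition}\label{prop:recover}
If $\Ad(e^{ih_K})$ and $\Ad(e^{ih_{K'}})$ are conjugate in $\Aut(A)$, then $K$ and $K'$ are homeomorphic.
\end{proposition}

\begin{proof}
Let $\mathcal{F}_K$ be the closed face of states of $\wt A$ vanishing on $h_K$. It consists of the states $\omega$ with $\omega(\varphi(e_n))=1$ for all $n$, so it contains $\eta\Theta$ for every state $\eta$ of $B_K$. Conversely, if $\omega\in\mathcal{F}_K$, then \eqref{eq:exc} gives
\[
|\omega(a)|\leq\limsup_n\|\varphi(e_{n+1})a\varphi(e_{n+1})\|\leq\|\Theta(a)\|.
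\]
Hence $\omega=\eta\Theta$ for a unique state $\eta$. Thus $\mathcal{F}_K$ is affinely homeomorphic to the state space of $B_K$.

If $\omega\in\mathcal{F}_K$ has GNS representation $\pi_\omega$, then both $0$ and $1$ belong to the spectrum of $\pi_\omega(h_K)$. This is clear for $0$. For $1$, the element $v=s_1e_2\in T$ satisfies $hv=v$ and $v^*v=e_2^2$, so $\pi_\omega\varphi(v)\neq0$.

Now let $\gamma$ conjugate $\Ad(e^{ih_K})$ to $\Ad(e^{ih_{K'}})$, and extend it to $\wt A$. Then $e^{i\gamma(h_K)}e^{-ih_{K'}}$ is central. As $\gamma(h_K)$ and $h_{K'}$ are positive contractions, it follows that they commute, and that their difference $z$ is central. Let $\omega$ be a pure state vanishing on one of these two elements. Their images under $\pi_\omega$ differ by the scalar $\pi_\omega(z)$. Both spectra lie in $[0,1]$, and one of them contains $0$ and $1$. So $\pi_\omega(z)=0$, and $\omega$ vanishes on both elements. By the Krein--Milman theorem, $\gamma$ induces an affine homeomorphism between $\mathcal{F}_K$ and $\mathcal{F}_{K'}$.

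By Kadison's theorem \cite{Kad}, an affine homeomorphism between state spaces of unital C*-algebras comes from a Jordan isomorphism. It therefore preserves the characters, which are the states $\eta$ with $\eta(b^2)=\eta(b)^2$ for all self-adjoint $b$.
\end{proof}

\section{Conjugacy of automorphisms of non-type I C*-algebras}\label{sec:conj}

\subsection{Corrections commuting with \texorpdfstring{$h_K$}{hK}}

Fix $K\in\mathcal{X}$, and let $X=\wt A\otimes_\Theta B_K$ be the Hilbert $B_K$-module associated with $\Theta$. The algebra $\wt A$ acts on $X$ by adjointable operators. The vector $\Omega=1\otimes1$ satisfies $\langle\Omega,a\Omega\rangle=\Theta(a)$, and hence $\varphi(e_n)\Omega=\Omega$. For $\lambda>0$, consider the right ideal
\[
\mathcal{R}_\lambda=\{a\in\wt A\colon h_Ka=\lambda a\}.
\]
Put $X_\lambda=\overline{\mathcal{R}_\lambda\Omega}$ for $\lambda>0$, and $X_0=\Omega B_K$.

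\begin{lemma}\label{lem:diag}
The spaces $X_\lambda$, for $\lambda\geq0$, are pairwise orthogonal submodules whose span is dense in $X$.
\end{lemma}

\begin{proof}
They are orthogonal because $h_K$ acts on $X_\lambda$ as the scalar $\lambda$. For $b\in B_K$, the inner product of $\varphi(f_nb^{(n)})\Omega-\Omega b$ with itself is \eqref{eq:defect}, so $\varphi(f_nb^{(n)})\Omega\to\Omega b$. It follows that each $X_\lambda$ is a submodule, and that $\wt A\Omega$ is dense in $X$. Together with \eqref{eq:exc}, it also gives
\[
\varphi(e_{n+1})a\Omega=\varphi(e_{n+1})a\varphi(e_{n+1})\Omega\to\Omega\Theta(a)\in X_0\qquad(a\in\wt A).
\]
So it is enough to show that each $\varphi(1-e_n)a\Omega$ lies in the closed span of the $X_\lambda$. By Proposition \ref{prop:glimm}(3), this vector is the limit of $\varphi((1-e_n)(1-\chi_m))a\Omega$ as $m\to\infty$.

Let $h_n=1-\sum_{l\leq n}2^{-l}e_l$. Then $h_n\geq2^{-n}$ and $h(1-e_n)=(1-e_n)h_n$. The function $h_n$ is constant on each component of $[0,\infty]\setminus(P_1\cup\cdots\cup P_n)$. For $m>n$, the support of $1-\chi_m$ is a compact subset of this open set. Thus $1-\chi_m$ is a finite sum of continuous functions $g$, each supported in one component. Let $\sum_\lambda\lambda p_\lambda$ be the spectral decomposition of the value of $h_n$ on that component. Then $gp_\lambda$ belongs to $T$, being $g$ times a polynomial in $h_n$, and $\varphi((1-e_n)gp_\lambda)\in\mathcal{R}_\lambda$. Summing over $g$ and $\lambda$ finishes the proof.
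\end{proof}

\begin{lemma}\label{lem:sa}
Let $x_n\in D_n$ be a bounded sequence of self-adjoint elements with $\|[x_n,b^{(n)}]\|\to0$ for all $b\in B_K$. Let $F\subseteq\wt A$ be finite and let $\varepsilon>0$. Then there are $m$ and self-adjoint elements $c_n\in\wt A$ such that $c_n$ commutes with $h_K$, $c_n\varphi(e_m)=0$, and
\[
\limsup_n\|[\varphi(x_n)+c_n,a]\|\leq\varepsilon\qquad(a\in F).
\]
\end{lemma}

\begin{proof}
We may assume that $\|x_n\|\leq1$. We claim that for finite rows $y=(y_j)$ and $z=(z_j)$ over $\wt A$,
\begin{equation}\label{eq:norm}
\limsup_n\Big\|\sum_jy_j\varphi(x_n)z_j^*\Big\|\leq\Big\|\sum_j\theta_{y_j\Omega,z_j\Omega}\Big\|.
\end{equation}
Let $Y$ and $Z$ be the square roots of the positive matrices $(\Theta(y_i^*y_j))$ and $(\Theta(z_i^*z_j))$ over $B_K$. The right side of \eqref{eq:norm} is $\|YZ\|$. Write $x_n$ also for its diagonal amplification. Using the C*-identity and \eqref{eq:exc} twice, we get
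\begin{align*}
\|y\varphi(x_n)z^*\|&=\|\varphi(Y^{(n)}x_n)z^*\|+o(1)\\
&=\|\varphi(Y^{(n)}x_nZ^{(n)})\|+o(1)\leq\|x_n(YZ)^{(n)}\|+o(1).
\end{align*}
This proves the claim.

The algebra $\cK(X_\lambda)$ has an approximate unit of contractions which are finite sums $\sum_j\theta_{\xi_j,\xi_j}$. After a small perturbation and rescaling, the $\xi_j$ can be taken in $\mathcal{R}_\lambda\Omega$. By Lemma \ref{lem:diag}, the convex set of contractions of the form
\[
k=\theta_{\Omega,\Omega}+\sum_{j=1}^N\theta_{a_j\Omega,a_j\Omega},\qquad a_j\in\mathcal{R}_{\lambda_j},\quad\lambda_j>0,
\]
contains an approximate unit for $\cK(X)$. By Arveson's convexity argument \cite{Arv}, it contains an element $k$ with $\|[k,a]\|\leq\varepsilon$ for $a\in F$.

Put $c_n=\sum_ja_j\varphi(x_n)a_j^*$. Multiplying the $j$-th summand by $h_K$ on either side multiplies it by $\lambda_j$, so $c_n$ commutes with $h_K$. Since $\|e_mh^l\|\leq2^{(1-m)l}$ for all $l$, we have $\varphi(e_m)a_j=0$ as soon as $2^{1-m}<\lambda_j$. Finally, with $a_0=1$,
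\[
[\varphi(x_n)+c_n,a]=\sum_{j=0}^N\big(a_j\varphi(x_n)(a^*a_j)^*-(aa_j)\varphi(x_n)a_j^*\big).
\]
By \eqref{eq:norm}, the upper limit of the norm of this element is at most $\|[k,a]\|$.
\end{proof}

Let $\mathcal{G}_K$ be the group of unitaries $c\in\wt A$ which commute with $h_K$ and satisfy $c\varphi(e_m)=\varphi(e_m)$ for some $m$. Such a unitary commutes with $\varphi(D_n)$ for all large $n$.

\begin{proposition}\label{prop:unitary}
Let $u_n\in1+D_n$ be unitaries with $\|[u_n,b^{(n)}]\|\to0$ for all $b\in B_K$. Let $F\subseteq\wt A$ be finite and let $\varepsilon>0$. For all large $n$, there is $c\in\mathcal{G}_K$ with $\|[\varphi(u_n)c,a]\|<\varepsilon$ for $a\in F$.
\end{proposition}

\begin{proof}
Consider the projection $p_n=\frac12(1-s_n)r_n(1-s_n)^*\leq r_{n-1}$, and note that $(1-2p_n)r_n=s_nr_n$. Put $x_n=\pi f_np_n\in D_{n-1}$. Since $f_n=1$ wherever $u_n\neq1$,
\[
v_n:=e^{ix_n}u_n^*e^{-ix_n}=1+s_n(u_n^*-1)s_n^*.
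\]
The element $v_n-1$ is supported in $[n+1,\infty]$ and under the projection $r_{n-1}-r_n$, where $h$ is the scalar $2^{1-n}$. Hence $\varphi(v_n)\in\mathcal{G}_K$. Moreover
\[
u_nv_n=e^{iy_n}e^{-ix_n},\qquad\text{where }y_n=u_nx_nu_n^*\in D_{n-1}.
\]
The element $s_n$ commutes with $b^{(n-1)}$, while $r_n$ and $u_n$ commute with it asymptotically by \eqref{eq:comm}. So Lemma \ref{lem:sa} applies to both $(x_n)$ and $(y_n)$, with the index shifted by one. Let $c_n$ and $c_n'$ be the respective corrections for the tolerance $\varepsilon/3$. For large $n$ they annihilate $\varphi(D_{n-1})$, and therefore
\[
e^{i(\varphi(y_n)+c_n')}e^{-i(\varphi(x_n)+c_n)}=\varphi(u_n)\,\varphi(v_n)e^{ic_n'}e^{-ic_n}.
\]
Take $c=\varphi(v_n)e^{ic_n'}e^{-ic_n}$, and use that $\|[e^{iz},a]\|\leq\|[z,a]\|$ for self-adjoint $z$.
\end{proof}

\subsection{Unitaries associated with a homeomorphism}

In this subsection, primes indicate the objects associated with a second set $K'\in\mathcal{X}$.

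\begin{proposition}\label{prop:path}
Suppose that $K$ and $K'$ are homeomorphic. Then there are unitaries $W_n\in T$ such that:
\begin{enumerate}
\item $W_nhW_n^*\to h'$;
\item $W_n^*W_m\in1+D_n$ and $W_nW_m^*\in1+D_n'$ for $m\geq n$;
\item $\sup_{m\geq n}\|[W_n^*W_m,b^{(n)}]\|\to0$ and $\sup_{m\geq n}\|[W_nW_m^*,b'^{(n)}]\|\to0$ for all $b\in B_K$ and $b'\in B_{K'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Oxtoby and Prasad \cite[Theorem 4]{OP} proved that a homeomorphism between $Z$-sets of $Q$ which preserves the product Lebesgue measure extends to a measure preserving homeomorphism of $Q$. Compact subsets of a face are null $Z$-sets. So there is a measure preserving homeomorphism $\vartheta$ of $Q$ with $\vartheta(K)=K'$. The map $b\mapsto b'=b\circ\vartheta^{-1}$ is an isomorphism from $B_K$ onto $B_{K'}$.

Cut each of the first $n$ coordinates into $2^n+1$ equal intervals. This divides $Q$ into cells $C_x\ni x$, for $x\in Q_n$, of equal measure and of diameter at most $2^{-n}$. The image under $\vartheta$ of a union of $l$ cells meets at least $l$ cells. As in \cite[Lemma 3.6]{Dai}, Hall's theorem gives a permutation $\sigma$ of $Q_n$ such that $\vartheta(C_x)$ meets $C_{\sigma(x)}$ for all $x$. The corresponding unitaries $w_n$ on $H_n$ satisfy $\|w_n\rho_n(b)-\rho_n(b')w_n\|\to0$. Put $w_0=1$.

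We next define a path of unitaries $Y_n(s)$, $s\in[0,1]$, on $H_n\otimes\C^{k_{n+1}}$. Start from $w_n\otimes1$, and rotate the last factor $\C^2$ by a right angle, reaching a unitary $Y$. The partial isometry $v=V_n'w_{n+1}(YV_n)^*$ has orthogonal initial and final projections. Continue along $\exp(t(v-v^*))Y$ for $0\leq t\leq\pi/2$. The resulting path satisfies
\[
Y_n(0)=w_n\otimes1,\qquad Y_n(1)V_n=V_n'w_{n+1}.
\]
By \eqref{eq:comm}, $v$ asymptotically commutes with $\rho_n(b')\otimes1$. Therefore
\[
\eta_n(b):=\sup_s\|Y_n(s)(\rho_n(b)\otimes1)-(\rho_n(b')\otimes1)Y_n(s)\|\to0.
\]

Define a continuous path of unitaries by $W(0)=1$ and
\[
W(n+s)=W(n)(1-r_n)+(\iota_n'\otimes1)Y_n(s)(\iota_n\otimes1)^*\qquad(0\leq s\leq1).
\]
This is consistent, because inductively $W(n)\iota_n=\iota_n'w_n$. We have $W(t)\in\sF_n$ for $t\leq n$. For $t\geq n$ we have $W(n)^*W(t)\in1+r_n\sF r_n$ and $W(t)r_nW(t)^*=r_n'$. Put $W_n(t)=W(\min\{t,n+1\})$. Then (2) holds. So does (1), since $W_ne_jW_n^*=e_j'$ for $j\leq n+1$.

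For (3), it is enough to prove that
\begin{equation}\label{eq:unif}
\sup_{t\geq n}\|W(t)b^{(n)}-b'^{(n)}W(t)\|\to0.
\end{equation}
For $m\geq n$, consider the block diagonal element
\[
\Delta_{n,m}(b)=\sum_{j=n}^{m-1}(r_j-r_{j+1})b^{(j)}(r_j-r_{j+1})+b^{(m)}.
\]
If $b$ is Lipschitz, then telescoping and \eqref{eq:comm} give $\sup_{m\geq n}\|b^{(n)}-\Delta_{n,m}(b)\|\to0$. The maps $\Delta_{n,m}$ are contractive, so this holds for all $b$. The same is true for $K'$. Now let $t\in[m,m+1]$. The unitary $W(t)$ carries each block of $\Delta_{n,m}$ to the corresponding primed block, and it agrees with $W(j+1)$ on $r_j-r_{j+1}$. Estimating block by block,
\[
\|W(t)\Delta_{n,m}(b)-\Delta_{n,m}'(b')W(t)\|\leq\sup_{j\geq n}\eta_j(b).
\]
This proves \eqref{eq:unif}.
\end{proof}

\subsection{Borel reduction}

\begin{theorem}\label{thm:A}
Let $A$ be a separable C*-algebra which is not of type I. For $K,K'\in\mathcal{X}$, the following are equivalent:
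\begin{enumerate}
\item $K$ and $K'$ are homeomorphic;
\item $\gamma(h_K)=h_{K'}$ for some approximately inner automorphism $\gamma$ of $\wt A$;
\item $\Ad(e^{ih_K})$ and $\Ad(e^{ih_{K'}})$ are conjugate in $\Aut(A)$.
\end{enumerate}
Consequently, conjugacy of automorphisms of $A$, and its restriction to inner automorphisms, are complete orbit equivalence relations. In particular they are complete analytic sets.
\end{theorem}

\begin{proof}
Clearly (2) implies (3), and (3) implies (1) by Proposition \ref{prop:recover}. Assume (1), and let $(W_n)$ be as in Proposition \ref{prop:path}. Given a finite $F\subseteq\wt A$ and $\varepsilon>0$, the following holds for all large $n$ and \emph{all} $m\geq n$: there is $c\in\mathcal{G}_K$ such that $\varphi(W_n^*W_m)c$ commutes with $F$ up to $\varepsilon$. Otherwise we could choose a bad $m$ for infinitely many $n$, and contradict Proposition \ref{prop:unitary}. The same statement holds for $W_nW_m^*$ and $\mathcal{G}_{K'}$.

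Let $(F_i)$ be an increasing sequence of finite sets with dense union in $\wt A$. We choose $n_0<n_1<\cdots$ and unitaries
\[
x_i=\begin{cases}\varphi(W_{n_i}^*W_{n_{i+1}})c_i,\quad c_i\in\mathcal{G}_K,&\text{for $i$ even},\\
\varphi(W_{n_i}W_{n_{i+1}}^*)c_i,\quad c_i\in\mathcal{G}_{K'},&\text{for $i$ odd}.\end{cases}
\]
With $y_{-2}=y_{-1}=1$ and $y_i=y_{i-2}x_i$, we require that
\begin{itemize}
\item $x_i$ commutes with $F_i\cup y_{i-2}^*F_iy_{i-2}$ up to $2^{-i}$;
\item $c_{i-2},c_{i-4},\ldots$ commute with $\varphi(D_{n_i})$ if $i$ is even, and with $\varphi(D_{n_i}')$ if $i$ is odd.
\end{itemize}
Both requirements can be met by taking $n_i$ large once $x_{i-2}$ is known. The choices are made in the order $n_0,n_1,c_0,n_2,c_1,n_3,\ldots$.

By the first requirement, the sequences $\Ad(y_{2i})$ and $\Ad(y_{2i+1})$ converge pointwise, and so do their inverses. Hence, if $z_i=y_{2i+1}^*\varphi(W_{n_0})y_{2i}$, then $\Ad(z_i)$ converges to an automorphism $\gamma$. By the second requirement and induction,
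\[
z_i=(c_1c_3\cdots c_{2i+1})^*\,\varphi(W_{n_{2i+2}})\,(c_0c_2\cdots c_{2i}).
\]
The last factor commutes with $h_K$, and the first with $h_{K'}$. Thus
\[
\|z_ih_Kz_i^*-h_{K'}\|\leq\|W_{n_{2i+2}}hW_{n_{2i+2}}^*-h'\|\to0,
\]
which proves (2).

The map $K\mapsto\Ad(e^{ih_K})$ is therefore a Borel reduction from homeomorphism to conjugacy. By Zielinski's theorem \cite[Theorem 1]{Zie}, every orbit equivalence relation of a Polish group action is Borel reducible to homeomorphism of compact subsets of the Hilbert cube. Conjugacy is itself induced by a continuous action of $\Aut(A)$, and the inner automorphisms form an invariant Borel set. The last assertions follow.
\end{proof}

An equivalence relation is \emph{smooth} if it is Borel reducible to equality of real numbers. Orbit equivalence relations of compact groups are smooth, and a simple unital C*-algebra of type I is a matrix algebra. This gives the following dichotomy.

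\begin{corollary}\label{cor:dich}
Let $A$ be a simple separable unital C*-algebra. Conjugacy of automorphisms of $A$ is smooth if $A$ is a matrix algebra. Otherwise it is a complete orbit equivalence relation, and hence is neither Borel nor classifiable by countable structures.
\end{corollary}

\section{Cocycle conjugacy of automorphisms of \texorpdfstring{$\cZ$}{Z}-stable C*-algebras}\label{sec:cocycle}

\subsection{Background on equivariant \texorpdfstring{$K$}{K}-theory}\label{sub:K}

Fix $d\geq2$ and let $G=\Z/d\Z$. Let $\chi$ generate the dual group, let $\zeta=e^{2\pi i/d}$, and put $R=\Z[1/d,\zeta]$. The map $\chi\mapsto\zeta$ exhibits $R$ as a localization of the representation ring $R(G)$, in which the regular representation becomes $0$ and $\chi-1$ becomes a unit. For a $G$-C*-algebra $B$, set
\[
\bK(B)=K_0^G(B)\otimes_{R(G)}R.
\]
This $R$-module is unchanged when the action is perturbed by a $G$-cocycle. The functor $\bK$ is continuous and $KK^G$-invariant, and it has six-term exact sequences together with its analogue in degree one. Algebras for which no action is specified carry the trivial one.

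Let $G$ permute the factors of $\cZ^{\otimes d}$ cyclically, and put $Y=\cZ\otimes\cZ^{\otimes d}\otimes\cZ$. Tensor powers over a finite $G$-set take $KK$-equivalences to $KK^G$-equivalences; see \cite[Theorem 2.1]{Izu19} and \cite[Lemma 2.4]{CEKN}. Hence the unital maps from $\C$ to $\cZ^{\otimes d}$ and to $Y$ are $KK^G$-equivalences.

We identify contractive completely positive order zero maps with homomorphisms from cones \cite{WZ}. Let $W=\ell^2(G)\oplus\C_\chi$. The representation $(\C^3)^{\otimes d}$ contains two copies of $\ell^2(G)$, and hence contains $W$. So the $d$-th tensor power of an order zero map $\M_3\to\cZ$ of norm one restricts to an equivariant order zero map $\End(W)\to\cZ^{\otimes d}$ of norm one. We write $\M_d$ for the $G$-algebra $\End(\ell^2(G))$, a corner of $\End(W)$.

\subsection{Actions on the Jiang--Su algebra}

The next construction introduces equivariant $K$-theory through a building block and then passes to a simple limit. This scheme goes back to Blackadar \cite{Bla}; for the use of mapping cones, see also \cite{BKP}.

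\begin{proposition}\label{prop:Z}
There is a Borel map assigning to each countable torsion free abelian group $M$ a faithful action $\beta_M$ of $G$ on $\cZ$, such that:
\begin{enumerate}
\item isomorphic groups give conjugate actions;
\item for every separable $G$-C*-algebra $B$, there is an isomorphism of $R$-modules $\bK(B\otimes(\cZ,\beta_M))\cong\bK(B)\otimes_\Z(\Z^2\oplus M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The building block.} Let $U$ be the UHF-algebra of type $d^\infty$ with the trivial action, and let $U'$ be the $G$-algebra $\M_d^{\otimes\infty}$. Put
\[
L=\{f\in C_0((0,1],U\otimes U')\colon f(1)\in U\otimes1\}.
\]
Then $K_*(L)=0$, since $U\to U\otimes U'$ is an isomorphism on $K$-theory. Tensoring with $U'$ kills the localized groups in both degrees, because the connecting maps are multiplication by the regular representation. So the exact sequence of the mapping cone gives $\bK(B\otimes L)\cong\bK(B\otimes U)\cong\bK(B)$.

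Let $C_M$ be the unital AF-algebra with dimension group $\Z[1/d]\oplus M$, strictly ordered by the first coordinate, and with unit $(1,0)$. This group has a unique state. Hence there is a unital embedding $\kappa\colon C_M\to U$, unique up to approximate unitary equivalence. With $S=C_0(\mathbb{R})$, put
\[
I=S\otimes S\otimes L\otimes C_M,\qquad I_U=S\otimes S\otimes L\otimes U.
\]
Then $K_*(I)=0$ and $\bK(B\otimes\wt I)\cong\bK(B)\otimes(\Z^2\oplus M)$.

\emph{The connecting map.} Embed the dimension drop algebra $Z_{2,3}\subseteq C([0,1],\M_2\otimes\M_3)$ unitally in $\cZ$ \cite{JS}. Let $p=(e_{11}\otimes1)\vee(1\otimes e_{11})$, a projection of rank $4$, and let $Z_1=\{f\in Z_{2,3}\colon f=pfp\}$. The loops
\[
z\mapsto1+(z^2-1)e_{11}\otimes1,\qquad z\mapsto1+(z^3-1)1\otimes e_{11}\qquad(|z|=1)
\]
both have determinant $z^6$. So they are homotopic as based loops of unitaries in $1+p\M_6p$. Such a homotopy defines a homomorphism $\iota\colon S\to S\otimes Z_1$. Evaluation at an interior point is injective on $K_0(Z_{2,3})=\Z[1]$. Therefore, as a map into $S\otimes\cZ$, $\iota$ has the $KK$-class of $f\mapsto f\otimes1$. Choose a positive $y\in Z_{2,3}$ orthogonal to $Z_1$ and with spectrum $[0,1]$.

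A space filling curve embeds $C_0(\mathbb{R}^2\times(0,1])$ in $C_0(0,1]$. Thus, forgetting the action, $I_U$ embeds in $C_0((0,1],U)$. Placing the $d$ translates of this embedding on the diagonal gives an equivariant embedding of $I_U$ in $C_0((0,1],\M_d\otimes U)$. This cone embeds equivariantly in $Y$: take the tensor product of $y$, an equivariant order zero map $\M_d\to\cZ^{\otimes d}$ of norm one, and an order zero map $U\to\cZ$ of norm one. The last map exists because $Z_{d^\infty,(d+1)^\infty}$ embeds in $\cZ$ \cite{RW}. Let $j\colon I_U\to Y$ be the composite embedding.

Applying $\iota$ to the first factor of $I$, with $Z_1$ placed in the first factor of $Y$, gives $\iota'\colon I\to I\otimes Y$. Its range is orthogonal to $1\otimes j(I_U)$. So there is a unital equivariant embedding $\Phi\colon\wt I\to\wt I\otimes Y$ with
\[
\Phi(x)=\iota'(x)+1\otimes j((\id\otimes\kappa)(x))\qquad(x\in I).
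\]
Let $Z_M=\varinjlim(\wt I\otimes Y^{\otimes n},\Phi\otimes\id)$. Since $j$ factors through a cone, $\Phi$ has the $KK^G$-class of $x\mapsto x\otimes1$, and so it is a $KK^G$-equivalence. This proves (2) with $Z_M$ in place of $(\cZ,\beta_M)$. The action on $Z_M$ is faithful because the action on $Y$ is.

\emph{The limit is $\cZ$.} A nonzero ideal of $\wt I\otimes Y^{\otimes n}$ contains $x\otimes1$ for some nonzero positive $x\in I$. The element $\Phi(x)$ dominates a nonzero positive element of $1\otimes Y$, and so it is full. Hence $Z_M$ is simple. Tracial states on $Z_M$ correspond to sequences of tracial states on $\wt I$ compatible under $\tau\mapsto(\tau\otimes\mathrm{tr})\Phi$. Such sequences exist by compactness. This map contracts the distance $\|(\tau-\tau')|_I\|$ by the factor $1-\mathrm{tr}(y)<1$, so there is exactly one. Moreover, $Z_M$ is nuclear and $\cZ$-stable, satisfies the UCT, and has $(K_0,[1],K_1)=(\Z,1,0)$. Simple separable unital C*-algebras with these properties and a unique trace are isomorphic to $\cZ$, by \cite{SWW} and \cite[Corollary D]{TWW}.

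\emph{Independence of choices.} If $M\cong M'$ then $C_M\cong C_{M'}$, so for (1) we need only vary $\kappa$. Let $(a_k)$ be an invariant approximate unit of $S\otimes S\otimes L$. For self-adjoint $b\in U$, the invariant unitaries $\exp(ia_k\otimes b)\in1+I_U$ implement $\id\otimes\Ad(e^{ib})$ in the limit. Their images under $1\otimes j$ commute with the range of $\iota'$. The unitary group of $U$ is connected, so any two choices of $\Phi$ are approximately unitarily equivalent through invariant unitaries. Elliott's intertwining argument, run with these unitaries, gives an equivariant isomorphism of the limits.

\emph{Borel selection.} A Bratteli diagram for $C_M$ can be selected in a Borel way \cite[Section 4]{GL}. One can then select $\kappa$ level by level among the countably many embeddings sending matrix units to sums of standard matrix units. Tensor products and inductive limits are Borel operations \cite{FTT,GL}, so $Z_M$ and its action have Borel codes. Code an isomorphism $\phi\colon\cZ\to Z_M$ by the distances between the $\phi$-images of a fixed dense sequence of $\cZ$ and the terms of the coded dense sequence of $Z_M$. The pairs $(M,\phi)$ then form a standard Borel space. The group $\Aut(\cZ)$ acts on it in a Borel way, and the orbits are the fibers of $(M,\phi)\mapsto M$. A smooth orbit equivalence relation has a Borel transversal \cite{Bur}. This selects $\phi$ as a Borel function of $M$, and we transport the action along $\phi$ to obtain $\beta_M$.
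\end{proof}

\subsection{Limits of actions}

The following lemma moves an action from a C*-algebra to a subalgebra onto which it approximately retracts.

\begin{lemma}\label{lem:limit}
Let $(B,\beta)$ be a separable $G$-C*-algebra, let $A\subseteq B$ be a subalgebra, and let $\mathcal{I}$ be a countable family of invariant ideals of $B$. Suppose that a homomorphism $j\colon B\to A_\infty$ and a unitary $u\in(\wt B)_\infty$ satisfy the following conditions:
\begin{enumerate}
\item $j(a)=a$ for $a\in A$, and $j(I)\subseteq(I\cap A)_\infty$ for $I\in\mathcal{I}$;
\item $\psi=\Ad(u)j\colon B\to B_\infty$ is equivariant;
\item for $I\in\mathcal{I}$, the map $\psi_*\colon K_0^G(I)\to K_0^G(I_\infty)$ is a module endomorphism $S_I$ of $K_0^G(I)$ followed by the canonical map, and the $S_I$ are compatible with inclusions.
\end{enumerate}
Then there is an action $\nu$ of $G$ on $A$, leaving each $I\cap A$ invariant, such that
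\[
K_0^G(I\cap A,\nu)\cong\varinjlim(K_0^G(I),S_I)
\]
as $R(G)$-modules, compatibly with inclusions.
\end{lemma}

\begin{proof}
We adjoin units, extending $S_I$ by the identity on $R(G)$. By an element \emph{over} an algebra we mean an element of its tensor product with $\End(V)$, for one of the countably many finite dimensional representations $V$ of $G$. Call a projection \emph{almost invariant} if all its translates are at distance less than $1/8$ from it. It then has an equivariant $K$-class, namely that of the spectral projection of its average.

For a unitary $z\in\wt B$, let $\beta^z=\Ad(z^*)\beta\Ad(z)$. We identify $K_0^G(\wt I,\beta^z)$ with $K_0^G(\wt I,\beta)$ through $\Ad(z)$. If the unitaries $z^{(m)}$ represent $uj(z)$, then $\Ad(uj(z))j=\psi\Ad(z)$. So $j$ intertwines $\beta^z$ with the coordinatewise action $(\beta^{z^{(m)}})_m$, and it induces $S_I$.

Put $z_0=1$. We will take $z_{n+1}$ to be a late term of the sequence representing $uj(z_n)$, and we write $\beta_n=\beta^{z_n}$. For an element $x$ over $\wt B$ or $\wt I$, let $x'$ be the corresponding term of a sequence over $\wt A$ or $\wt{I\cap A}$ representing $j(x)$. We take $x'$ to be a projection if $x$ is one, and $x'=x$ if $x$ is over $\wt A$. By going far enough along the sequence, we can meet finitely many requirements of the following two kinds.
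\begin{enumerate}
\item[(a)] A strict upper bound on the norm of a $*$-polynomial in some elements $x$ and their $\beta_n$-translates remains valid for the $x'$ and their $\beta_{n+1}$-translates.
\item[(b)] If $p$ is an almost $\beta_n$-invariant projection over $\wt I$, with class $[p]_n$, then $p'$ is almost $\beta_{n+1}$-invariant and $[p']_{n+1}=S_I[p]_n$.
\end{enumerate}
We keep a finite list of elements and requirements. Whatever enters the list stays on it, in primed form, at all later stages. Note that an element is over $\wt A$ after one step, and never changes again. Fix enumerations of a dense subset of $A$, of a dense family of projections over the algebras $\wt{I\cap A}$, and of the classes in the groups $K_0^G(\wt I)$. At stage $n$ we add:
\begin{enumerate}
\item[(i)] for the first $n$ elements $a$ and for $g\in G$, the element $x=\beta_{n,g}(a)$, with the bound $\|\beta_{n,g}(a)-x\|<2^{-n}$;
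\item[(ii)] those of the first $n$ projections which are almost $\beta_n$-invariant;
\item[(iii)] for the first $n$ classes $c$ and for $m\leq n$, a pair of $\beta_n$-invariant projections representing $S_I^{n-m}c$, with the bound $1/16$ on the distance to their translates;
\item[(iv)] for any two listed projections over the same $\wt I$ whose classes agree, invariant projections and a partial isometry witnessing this, with bounds on the errors in their relations small enough for these relations to be stable.
\end{enumerate}

By (i), the sequence $\beta_{n,g}(a)$ converges to an element $\nu_g(a)$ of $A$, for every $a\in A$. These limits form an action of $G$, which preserves $I\cap A$ because each $\beta_n$ preserves $I$. A $\nu$-invariant projection $p$ over $\wt{I\cap A}$ is almost $\beta_n$-invariant for large $n$. By (ii) and (b), applied to a nearby listed projection, $[p]_{n+1}=S_I[p]_n$ for large $n$. Stability of the relations defining $K_0^G$ shows that $[p]\mapsto([p]_n)_n$ is a module homomorphism into $\varinjlim(K_0^G(\wt I),S_I)$. It is surjective by (iii), and injective by (iv). It commutes with inclusions and with the maps to $R(G)$, which proves the lemma.
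\end{proof}

\subsection{A model action}

\begin{proposition}\label{prop:model}
Let $A$ be a nonzero separable $\cZ$-stable C*-algebra. There are an action $\nu$ of $G$ on $A$ and a primitive ideal $\mathfrak{p}$ with the following property. Every ideal $J\not\subseteq\mathfrak{p}$ is $\nu$-invariant, and $\bK(J,\nu)\cong V_J\oplus R$ for some $\Q(\zeta)$-vector space $V_J$.
\end{proposition}

\begin{proof}
\emph{Step 1: an action with rational invariant.} The action on $Y$ is outer on the tracial von Neumann completion. So $Y\rtimes G$ is simple \cite{Kis} and has a unique trace. It is also $\cZ$-stable, and hence classes of positive trace in $K_0^G(Y)=R(G)$ are positive \cite{Ror}. For $k\geq1$, the class $(1+kd)-k[\ell^2(G)]$ has dimension one. It is therefore represented by an invariant projection over $Y$. Let $Y_k$ be the corresponding corner, which is isomorphic to $\cZ$ by cancellation. Under Morita equivalence, the natural map $\bK(B)\to\bK(B\otimes Y_k)\cong\bK(B)$ is multiplication by $1+kd$.

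A tensor power of a pure state of $\cZ$ gives a covariant irreducible representation of $Y$, and hence one of $Y_k$. An eigenvector for $G$ in this representation gives an invariant pure state of $Y_k$. Put
\[
A_1=A\otimes\bigotimes_{k\geq1}Y_k.
\]
From now on we identify $A$ with $A_1\otimes\cZ^{\otimes d}$, and we denote the resulting action by $\delta$. Every ideal $J$ comes from the first tensor factor, and so it is invariant. Moreover $\bK(J,\delta)$ is a $\Q(\zeta)$-vector space, since every prime not dividing $d$ divides infinitely many of the numbers $1+kd$.

Fix an invariant pure product state $\omega_1$ on $A_1$ and a pure state $\omega_0$ on $\cZ$. Let $(\pi,H,\xi)$ be the covariant GNS representation of $\omega=\omega_1\otimes\omega_0^{\otimes d}$, and put $\mathfrak{p}=\ker\pi$.

There are invariant positive contractions $a_n\in A_1$ which excise $\omega_1$ and satisfy $\omega_1(a_n)=1$. Indeed, the kernel of a pure state is $N+N^*$, where $N$ is its left kernel. So excision means that $\|xa_n\|\to0$ for $x\in N$, and this condition survives averaging over $G$. By Lemma \ref{lem:tools}, there are order zero maps $\sigma_n\colon\M_3\to\cZ$ such that $(\sigma_n(1))$ excises $\omega_0$ and $\pi_{\omega_0}\sigma_n$ contains the identity representation of $\M_3$. Let $C=C_0((0,1],\End(W))$. Restricting $a_n\otimes\sigma_n^{\otimes d}$ to $\End(W)$ gives equivariant homomorphisms $\kappa_n\colon C\to A$ and equivariant isometries $v_n\colon W\to H$ with
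\[
\pi(\kappa_n(g))v_n=v_ng(1)\qquad(g\in C).
\]
The invariant element $e=(\kappa_n(t\otimes1))_n\in A_\infty$ satisfies $eae=\omega(a)e^2$ for $a\in A$.

\emph{Step 2: a larger algebra.} Let $E=\{f\in C_0((0,1],\M_d)\colon f(1)\in\C1\}$. The boundary map of the extension $0\to S\otimes\M_d\to E\to\C\to0$ is multiplication by the regular representation. So evaluation at $1$ gives $\bK(E)\cong R$. Let
\[
B=A+\cK(H)\otimes E
\]
be the split extension of $A$ in which $a\in A$ multiplies the ideal as $\pi(a)\otimes1$, with its natural action. For an ideal $J\not\subseteq\mathfrak{p}$ of $A$, let $B_J=J+\cK(H)\otimes E$. Then $\bK(B_J)=\bK(J,\delta)\oplus R$.

Let $\mathcal{E}=\overline{eB_\infty e}$. We have $xay=\omega(a)xy$ for $x,y\in\mathcal{E}$ and $a\in\wt A$, and $\pi(\wt A)\xi=H$. Hence
\[
\Lambda(\theta_{\pi(a)\xi,\pi(b)\xi}\otimes x)=axb^*\qquad(a,b\in\wt A,\ x\in\mathcal{E})
\]
defines an equivariant homomorphism $\Lambda\colon\cK(H)\otimes\mathcal{E}\to B_\infty$ with $a\Lambda(y)=\Lambda((\pi(a)\otimes1)y)$. Every equivariant homomorphism $\eta\colon E\to\mathcal{E}$ thus gives an equivariant homomorphism
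\[
\widehat\eta\colon B\to B_\infty,\qquad\widehat\eta(a+y)=a+\Lambda((\id\otimes\eta)(y)).
\]
If $J\not\subseteq\mathfrak{p}$, then some $a\in J$ satisfies $\pi(a)\xi=\xi$, and this $a$ is a left unit for $\mathcal{E}$. So $\mathcal{E}\subseteq(B_J)_\infty$ and $\mathcal{E}\cap A_\infty\subseteq J_\infty$.

Let $E'=C+\End(W)\otimes E$ be the split extension of $C$ in which $g\in C$ multiplies the ideal as $g(1)\otimes1$. The formulas $g\mapsto(\kappa_n(g))_n$ and $m\otimes f\mapsto(v_nmv_n^*\otimes f)_n$ define an equivariant homomorphism $E'\to\mathcal{E}$, which we suppress from the notation.

\emph{Step 3: two maps from $E$ to $E'$.} Let $P\in\End(W)$ be the projection onto $\ell^2(G)$. Let $q_0$ be the projection onto the invariant line of $\ell^2(G)$, and $q_1$ the projection onto the additional summand $\C_\chi$. The ranges of $q_0\otimes1$ and $q_1\otimes1$ in $(\C\oplus\C_\chi)\otimes\ell^2(G)$ are both regular representations. So there is a path $q$ of invariant projections from the first to the second. It defines an invariant projection
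\[
P'=P-q_0+q\in P+\End(W)\otimes E,\qquad P'(1)=P-q_0+q_1.
\]
Complex Grassmannians are simply connected. Forgetting the action, $q$ is therefore homotopic, with fixed endpoints, to a path in $\End(\C\oplus\C_\chi)\otimes1$. This path can in turn be shrunk to its initial point. So $P'$ is homotopic to $P$ through projections in $P+\End(W)\otimes E$. Hence $P'=wPw^*$, where $w=e^{ix_1}\cdots e^{ix_l}$ for some self-adjoint $x_1,\ldots,x_l\in\End(W)\otimes E$.

Let $\eta_0\colon E\to C\subseteq E'$ be the corner inclusion, and let $\eta_1=\Ad(w)\eta_0$. Then
\[
\eta_1(f)=\eta_0(f)+f(1)(P'-P),
\]
so $\eta_1$ is equivariant, although $w$ need not be invariant. Since $C$ is contractible, the inclusion $\End(W)\otimes E\subseteq E'$ is an isomorphism on $K_0^G$. Thus evaluation at $1$ on both summands, $E'\to\End(W)$, is an isomorphism on $\bK$. Its composition with $\eta_1$ is $f\mapsto f(1)P'(1)$, which induces multiplication by the unit $\zeta-1$. So $\eta_1$ is an isomorphism on $\bK$.

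\emph{Step 4: passing to the limit.} Put $j=\widehat\eta_0$ and $\psi=\widehat\eta_1$. Then $j$ is the identity on $A$, and $j(B_J)\subseteq J_\infty$ for $J\not\subseteq\mathfrak{p}$. Let $(k_m)$ be an approximate unit of $\cK(H)$ which is quasicentral for $\pi(A)$, and put
\[
u_m=\exp(i\Lambda(k_m\otimes x_1))\cdots\exp(i\Lambda(k_m\otimes x_l)).
\]
These unitaries asymptotically commute with $A$, and $u_m\Lambda(y)\to\Lambda((1\otimes w)y)$ for $y\in\cK(H)\otimes E'$. So $\Ad(u_m)j\to\psi$ pointwise. A diagonal argument gives a unitary $u\in(\wt B)_\infty$ with $\Ad(u)j=\psi$.

On $K_0^G(B_J)=K_0^G(J)\oplus K_0^G(E)$, the map $\psi$ induces the endomorphism $\id\oplus S_0$ followed by the canonical map, where $S_0$ is the composition
\[
K_0^G(E)\xrightarrow{(\eta_1)_*}K_0^G(E')\cong K_0^G(\End(W)\otimes E)\xrightarrow{\Ad(v_n)_*}K_0^G(\cK(H)\otimes E)\cong K_0^G(E).
\]
The map $\Ad(v_n)_*$ is the Morita isomorphism, and it does not depend on $n$. By Step 3, $S_0$ becomes invertible after localization.

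Choose a countable family of ideals $J\not\subseteq\mathfrak{p}$ such that every ideal not contained in $\mathfrak{p}$ is the closure of a directed union of its members. For instance, use ideals generated by finitely many elements $(a-\varepsilon)_+$, with $a$ in a countable dense subset of $A_+$ and $\varepsilon$ rational. Lemma \ref{lem:limit}, applied to the corresponding ideals $B_J$, gives an action $\nu$ with $\bK(J,\nu)\cong\bK(J,\delta)\oplus R$ for $J$ in the family, compatibly with inclusions. The conclusion for all $J\not\subseteq\mathfrak{p}$ follows by continuity.
\end{proof}

\subsection{Isomorphism of torsion free modules}

Fix a prime $q\equiv1\pmod d$. Write $\Z_{(q)}$ for the localization of $\Z$ at $q$, and $\widehat\Z_q$ for the $q$-adic integers. A \emph{tagged} vector space is a vector space with a sequence of distinguished subspaces. Laskowski and Ulrich \cite[Theorem 1.4]{LU} proved that graph isomorphism is Borel reducible to isomorphism of countable tagged $\mathbb{F}_q$-vector spaces. The next lemma uses Corner's method of coding subgroups by $q$-adic numbers, in the manner of \cite{SU,LU}.

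\begin{lemma}\label{lem:alg}
There is a Borel map assigning to each countable tagged $\mathbb{F}_q$-vector space $X$ a countable reduced torsion free $\Z_{(q)}$-module $M_X$, such that $X\cong X'$ implies $M_X\cong M_{X'}$, and an isomorphism $R\otimes M_X\cong R\otimes M_{X'}$ of $R$-modules implies $X\cong X'$.
\end{lemma}

\begin{proof}
Let $L_0$ be the free $\Z_{(q)}$-module on the set $X$. Let $L_1$ be the kernel of $L_0\to X$, and let $L_2,L_3,\ldots$ be the preimages of the distinguished subspaces. Then $F=\bigoplus_iL_i$ is free. Let $F_0,F_1,\ldots$ list the summands $L_i$ and the graphs of the inclusions $L_i\to L_0$ for $i\geq1$. All of these are direct summands of $F$. Fix algebraically independent $\gamma_0,\gamma_1,\ldots\in\widehat\Z_q$, and put
\[
M_X=(\widehat\Z_q\otimes F)\cap\Big(\Q F+\sum_j\gamma_j\Q F_j\Big).
\]
This construction is Borel and respects isomorphisms. The group $M_X$ is pure in the free $\widehat\Z_q$-module $\widehat\Z_q\otimes F$. So it is reduced, and the condition $\gamma_jx\in M_X$ can be expressed in terms of its own $q$-adic topology. By algebraic independence,
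\[
\{x\in M_X\colon\gamma_jx\in M_X\}=F_j.
\]
As a group, $R\otimes M_X$ is a finite direct sum of copies of $M_X$, so the same condition defines $R\otimes F_j$ inside it. The module $R\otimes M_X$ therefore determines $R\otimes L_0$ with its submodules $R\otimes L_i$, and hence the tagged $R$-module $R\otimes X$. Since $q\equiv1\pmod d$, there is a ring homomorphism $R\to\mathbb{F}_q$. Extending scalars along it recovers $X$.
\end{proof}

\subsection{Borel reduction}

\begin{theorem}\label{thm:B}
Let $A$ be a nonzero separable $\cZ$-stable C*-algebra, and let $d\geq2$. There is a Borel map from countable graphs to automorphisms of $A$ of order $d$ which reduces isomorphism both to conjugacy and to cocycle conjugacy. In particular, conjugacy and cocycle conjugacy of automorphisms of $A$ are complete analytic sets, even when restricted to automorphisms of order $d$.
\end{theorem}

\begin{proof}
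It is enough to reduce isomorphism of countable tagged $\mathbb{F}_q$-vector spaces, and we may replace $A$ by $A'=A\otimes\cZ$. Let $\nu$ and $\mathfrak{p}$ be as in Proposition \ref{prop:model}. Let $\alpha_X$ be the automorphism of $A'$ generating the action $\nu\otimes\beta_{M_X}$. It has order $d$, and it is a Borel function of $X$. If $X\cong X'$, then $\alpha_X$ and $\alpha_{X'}$ are conjugate.

The ideal $\mathfrak{p}'=\mathfrak{p}\otimes\cZ$ of $A'$ is primitive. Every ideal $I\not\subseteq\mathfrak{p}'$ has the form $J\otimes\cZ$ with $J\not\subseteq\mathfrak{p}$. By Propositions \ref{prop:Z} and \ref{prop:model},
\[
\bK(I,\alpha_X)\cong V\oplus R^2\oplus(R\otimes M_X)
\]
for some $\Q(\zeta)$-vector space $V$. Here $V$ is the largest divisible subgroup. In the quotient by $V$, the submodule $R\otimes M_X$ is the largest $l$-divisible subgroup, for any prime $l$ not dividing $qd$. By Lemma \ref{lem:alg}, the module $\bK(I,\alpha_X)$ determines $X$ up to isomorphism, whichever ideal $I\not\subseteq\mathfrak{p}'$ is used.

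Suppose that $\gamma\alpha_X\gamma^{-1}=\Ad(u)\alpha_{X'}$. Then
\[
z=u\,\alpha_{X'}(u)\cdots\alpha_{X'}^{d-1}(u)
\]
is a central unitary multiplier, and $\alpha_{X'}(z)=u^*zu=z$. Choose a scalar $\lambda$ of modulus one which differs from the values of $z$ at $\mathfrak{p}'$ and at $\gamma(\mathfrak{p}')$. Let $I=\overline{(z-\lambda)A'}$. Neither $I$ nor $\gamma^{-1}(I)$ is contained in $\mathfrak{p}'$. A continuous branch of the $d$-th root on the circle with $\lambda$ removed gives an invariant central unitary multiplier $z_1$ of $I$ with $z_1^d=z$. Then $uz_1^*$ generates a $G$-cocycle for $\alpha_{X'}$ on $I$. Therefore
\[
\bK(\gamma^{-1}(I),\alpha_X)\cong\bK(I,\alpha_{X'}),
\]
and so $X\cong X'$.
\end{proof}

\section{Final comments and remarks}\label{sec:final}

Part (2) of Theorem \ref{thm:A} shows that the norm continuous flows $t\mapsto\Ad(e^{ith_K})$ are conjugate exactly when the compact sets are homeomorphic. So conjugacy of flows on any separable C*-algebra which is not of type I is also a complete orbit equivalence relation.

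No uniform answer is possible for algebras of type I. Conjugacy is smooth for matrix algebras, while for the algebra of continuous functions on the Cantor set it is bireducible with graph isomorphism \cite{CG}.

The automorphisms in Theorem \ref{thm:A} are all cocycle conjugate to the identity, so that theorem gives no information on cocycle conjugacy. The proof of Theorem \ref{thm:B} starts from the cyclic shift on $\cZ^{\otimes d}$. We know of no source of outer automorphisms of finite order on a general C*-algebra, and we leave the following open.

\begin{question}
Is cocycle conjugacy of automorphisms a complete analytic set for every separable C*-algebra which is not of type I?
\end{question}

Theorem \ref{thm:B} is only a lower bound. Cocycle conjugate automorphisms induce conjugate maps on the primitive ideal space and on the trace simplex, so the exact complexity should depend on these spaces.

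\begin{question}
For which simple separable nuclear $\cZ$-stable C*-algebras is cocycle conjugacy of automorphisms Borel bireducible with graph isomorphism?
\end{question}

\begin{thebibliography}{99}

\bibitem{AAP} C. A. Akemann, J. Anderson, and G. K. Pedersen, \emph{Excising states of C*-algebras}, Canad. J. Math. \textbf{38} (1986).

\bibitem{Arv} W. Arveson, \emph{Notes on extensions of C*-algebras}, Duke Math. J. \textbf{44} (1977).

\bibitem{BKP} D. J. Benson, A. Kumjian, and N. C. Phillips, \emph{Symmetries of Kirchberg algebras}, Canad. Math. Bull. \textbf{46} (2003).

\bibitem{Bla} B. Blackadar, \emph{Symmetries of the CAR algebra}, Ann. of Math. \textbf{131} (1990).

\bibitem{Bur} J. P. Burgess, \emph{A selection theorem for group actions}, Pacific J. Math. \textbf{80} (1979).

\bibitem{CG} R. Camerlo and S. Gao, \emph{The completeness of the isomorphism relation for countable Boolean algebras}, Trans. Amer. Math. Soc. \textbf{353} (2001).

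\bibitem{CEKN} S. Chakraborty, S. Echterhoff, J. Kranz, and S. Nishikawa, \emph{$K$-theory of non-commutative Bernoulli shifts}, arXiv:2210.09209.

\bibitem{Dai} X. Dai, W. Deng, Y. Shi, T. Wu, and Y. Yang, \emph{The Borel complexity of conjugacy for minimal compact systems}, arXiv:2612.11836.

\bibitem{FTT} I. Farah, A. S. Toms, and A. T\"ornquist, \emph{Turbulence, orbit equivalence, and the classification of nuclear C*-algebras}, J. Reine Angew. Math. \textbf{688} (2014).

\bibitem{GL} E. Gardella and M. Lupini, \emph{Conjugacy and cocycle conjugacy of automorphisms of $\mathcal{O}_2$ are not Borel}, arXiv:1404.3617.

\bibitem{Gli} J. Glimm, \emph{Type I C*-algebras}, Ann. of Math. \textbf{73} (1961).

\bibitem{Izu04} M. Izumi, \emph{Finite group actions on C*-algebras with the Rohlin property. I}, Duke Math. J. \textbf{122} (2004).

\bibitem{Izu19} M. Izumi, \emph{The $K$-theory of the flip automorphisms}, Adv. Stud. Pure Math. \textbf{80} (2019).

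\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless C*-algebra}, Amer. J. Math. \textbf{121} (1999).

\bibitem{Kad} R. V. Kadison, \emph{Transformations of states in operator theory and dynamics}, Topology \textbf{3} (1965), suppl. 2.

\bibitem{KLP} D. Kerr, M. Lupini, and N. C. Phillips, \emph{Borel complexity and automorphisms of C*-algebras}, J. Funct. Anal. \textbf{268} (2015).

\bibitem{Kis} A. Kishimoto, \emph{Outer automorphisms and reduced crossed products of simple C*-algebras}, Comm. Math. Phys. \textbf{81} (1981).

\bibitem{KOS} A. Kishimoto, N. Ozawa, and S. Sakai, \emph{Homogeneity of the pure state space of a separable C*-algebra}, Canad. Math. Bull. \textbf{46} (2003).

\bibitem{LU} M. C. Laskowski and D. S. Ulrich, \emph{Borel complexity of modules}, arXiv:2209.06898.

\bibitem{Lor} T. A. Loring, \emph{Lifting solutions to perturbing problems in C*-algebras}, Fields Institute Monographs, vol. 8, Amer. Math. Soc., 1997.

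\bibitem{Lup} M. Lupini, \emph{Unitary equivalence of automorphisms of separable C*-algebras}, Adv. Math. \textbf{262} (2014).

\bibitem{Nog} A. Noguchi, \emph{Automorphisms of a non-type I C*-algebra}, arXiv:1303.6855.

\bibitem{OP} J. C. Oxtoby and V. S. Prasad, \emph{Homeomorphic measures in the Hilbert cube}, Pacific J. Math. \textbf{77} (1978).

\bibitem{PS} G. Paolini and S. Shelah, \emph{Torsion-free abelian groups are Borel complete}, Ann. of Math. \textbf{199} (2024).

\bibitem{Ror} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal{Z}$-absorbing C*-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem{RW} M. R{\o}rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. \textbf{642} (2010).

\bibitem{Sab} M. Sabok, \emph{Completeness of the isomorphism problem for separable C*-algebras}, Invent. Math. \textbf{204} (2016).

\bibitem{SWW} Y. Sato, S. White, and W. Winter, \emph{Nuclear dimension and $\mathcal{Z}$-stability}, Invent. Math. \textbf{202} (2015).

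\bibitem{SU} S. Shelah and D. Ulrich, \emph{Torsion-free abelian groups are consistently $a\Delta^1_2$-complete}, arXiv:1804.08152.

\bibitem{TWW} A. Tikuisis, S. White, and W. Winter, \emph{Quasidiagonality of nuclear C*-algebras}, Ann. of Math. \textbf{185} (2017).

\bibitem{WZ} W. Winter and J. Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009).

\bibitem{Zie} J. Zielinski, \emph{The complexity of the homeomorphism relation between compact metric spaces}, Adv. Math. \textbf{291} (2016).

\end{thebibliography}

\end{document}
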